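\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\Q}{\mathcal Q}
\newcommand{\M}{\mathcal M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{\bf The Fr\"ohlich Polaron at Arbitrary Coupling:\\ Critical Momentum and Limiting Properties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Fr\"ohlich polaron describes an electron moving through a polar crystal. In three dimensions its ground state band has long been expected to end at a finite momentum, where it meets the essential spectrum. This was known for weak coupling. We prove it for every coupling constant: there is $P_c<\infty$ such that the Hamiltonian at total momentum $P$ has a ground state if and only if $|P|<P_c$. We then show that the binding energy vanishes quadratically at $P_c$ and that the quasi-particle weight vanishes linearly, both with convergent expansions. We also determine the spectral density at the threshold for $|P|\ge P_c$, and prove that there are only finitely many eigenvalues below the threshold for each $P\ne0$. The proofs carry over to Fock space an integrability test for principal eigenvalues of nonlocal operators.

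\medskip\noindent{\em Key words:} Polaron; Energy-momentum relation; Principal eigenvalue; Nonlocal operator; Threshold resonance.

\smallskip\noindent{\em AMS subject classifications:} 81Q10, 81V70, 47A10, 47A55
\end{abstract}

\tableofcontents

\section{Introduction}
This paper is concerned with the existence of ground states of the polaron at fixed total momentum, and with the way in which they disappear as the momentum grows. The model, due to Fr\"ohlich \cite{Fr}, couples one electron to the optical phonons of a crystal. At total momentum $P\in\R^3$ its Hamiltonian is
\begin{equation}\label{H}
H(P)=|P-P_f|^2+N-a(g)-a^*(g),\qquad g(k)=\frac{\sqrt\alpha}{\sqrt2\,\pi|k|},
\end{equation}
acting on the bosonic Fock space over $L^2(\R^3)$. Here $N$ is the number of phonons, $P_f$ is their momentum, and $\alpha>0$ is the coupling constant. The function $E(P)=\inf\sigma(H(P))$ is called the energy-momentum relation. We say that $H(P)$ has a ground state if $E(P)$ is an eigenvalue.

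A phonon costs one unit of energy whatever its momentum. Accordingly, the essential spectrum of $H(P)$ begins at
$$E_*:=E(0)+1,$$
which is the energy of a polaron at rest together with one phonon of momentum $P$. The question is whether $E(P)$ reaches $E_*$ at a finite momentum.

In 1965, Whitfield and Puff \cite{WP} argued at weak coupling that $E$ bends over and meets the continuum with zero slope. Such end points belong to the general picture of Pitaevskii \cite{Pi}, and Prokof'ev and Svistunov \cite{PS} observed one numerically for \eqref{H}. Spohn \cite{Sp} showed that the dimension matters: for polaron models in dimensions one and two, a ground state exists at every momentum. M{\o}ller \cite{Mo} located the essential spectrum for a class of models containing \eqref{H} and proved that $E(P)\to E_*$ as $|P|\to\infty$. In three dimensions and for small coupling, termination of the band was obtained by Angelescu, Minlos and Zagrebnov \cite{AMZ} for regular interactions and by Dahlb{\ae}k \cite{Da} for the Fr\"ohlich model.

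For arbitrary $\alpha$, Polzer \cite{Po} proved that $\{P:E(P)<E_*\}$ is either a ball or all of $\R^3$, and that there is no ground state outside its closure. Its conjectured boundedness was left open there. For large $\alpha$, the bounds of Mitrouskas, My\'sliwy and Seiringer \cite{MMS} and of Brooks and Seiringer \cite{BS} determine $E$ up to a small error. Such bounds cannot distinguish a small binding energy from a vanishing one. To our knowledge, the problem has remained open beyond weak coupling.

We prove that for every $\alpha>0$ the ball has a finite radius $P_c$, and that there is no ground state on its boundary. Moreover, there are $c_1,c_2>0$ such that, as $|P|\uparrow P_c$,
\begin{equation}\label{law}
E_*-E(P)\sim c_1^2\,(P_c-|P|)^2,\qquad Z(P)\sim c_2\,(P_c-|P|),
\end{equation}
where $Z(P)$ is the weight of the phonon vacuum in the ground state.

Our starting point is the method of Ducrot, Kang and Ruan \cite{DKR} for age-structured populations with nonlocal diffusion. They split the generator into a part that acts separately at each position $x$, with principal eigenvalue $\ell(x)$, and a positive integral operator that couples the positions. They then follow the product of the integral operator and the fibrewise resolvent down to the edge $\max\ell$. A principal eigenvalue exists if $1/(\max\ell-\ell)$ is not locally integrable, and it can fail to exist if this function is integrable and the kernel is small. This test builds on B\"urger \cite{Bu} and Coville \cite{Co}, and is a form of the Birman--Schwinger principle. For the polaron, the role of $x$ is played by the momentum $k$ of an emitted phonon. The fibre operator is $H(P-k)+1$, and the function to be tested is
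\begin{equation}\label{test}
k\mapsto\frac1{E(P-k)-E(0)}.
\end{equation}
It is locally integrable in $\R^3$. The coupling at its singularity is $g(P)$, which is small for large $|P|$ whatever the value of $\alpha$.

The obstacle is that each fibre contains a whole interacting phonon cloud, and the emitted phonon cannot be told apart from the phonons of the cloud. We deal with this in two ways. For large $|P|$, we attach the Birman--Schwinger weight $\min\{1,|P-k|\}$ to \emph{every} phonon. Conjugation by this unbounded change of norm alters all the fibre operators by the same term of size $1/|P|$, and it preserves their eigenvalues. This step is in the spirit of Combes and Thomas \cite{CT}. Near $P_c$ the momentum need not be large. There we split off the states made of a slow polaron and one more phonon. On these states $H(P)$ is a multiplication operator plus an integral operator with analytic kernel, while the rest of the problem is Fredholm at $E_*$. At weak coupling, a reduction to an operator of this type appears in \cite{AMZ}.

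Section \ref{s2} fixes the operators and spaces. Section \ref{s3} contains the weighted resolvent estimate and the reduction. In Section \ref{s4} we prove that the band terminates (Theorem \ref{main}) and that the discrete spectrum is finite for $P\neq0$ (Theorem \ref{finite}). In Section \ref{s5} we prove \eqref{law} (Theorem \ref{end}) and describe the threshold for $|P|\ge P_c$ (Theorem \ref{density}). Section \ref{s6} lists what remains open, and two auxiliary lemmas are proved in the Appendix.

Throughout, $\alpha>0$ is fixed and arbitrary, and there is no ultraviolet cutoff. The only results on the polaron that we use without proof are Theorem \ref{known} and Feynman's formula \eqref{FK}.

\section{Notations}\label{s2}
Let $\F=\bigoplus_{n\ge0}L^2_{\rm sym}(\R^{3n})$, with vacuum $\Omega$. We write $\psi=(\psi^{(n)})_{n\geq0}$, so that $\psi^{(0)}=\ip\Omega\psi$, and we write $\psi\ge0$ if all components are nonnegative. The operators $N$ and $P_f$ multiply $\psi^{(n)}$ by $n$ and by $k_1+\dots+k_n$. For an operator $A$ on $L^2(\R^3)$, $\Gamma(A)$ acts on $\psi^{(n)}$ as $A^{\otimes n}$, and $d\Gamma(A)$ acts as the sum of $A$ over the $n$ variables. For $\eta:\R^3\to\F$ set
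$$
(a(k)\psi)^{(n)}=\sqrt{n+1}\,\psi^{(n+1)}(k,\cdot),\qquad
a^*[\eta]^{(n)}=\frac1{\sqrt n}\sum_{j=1}^n\eta(k_j)^{(n-1)}(k_1,\dots,\widehat{k_j},\dots,k_n).
$$
For real $f$, let $a(f)\psi=\int f(k)a(k)\psi\,dk$ and $a^*(f)\psi=a^*[f(\cdot)\psi]$. If $f\in L^2$, both have norm at most $\|f\|_2\|(N+1)^{1/2}\psi\|$. We also recall that
\begin{equation}\label{dG}
\ip\psi{d\Gamma(A^*A)\psi}=\|(A\otimes1)\,a(\cdot)\psi\|^2_{L^2(\R^3;\F)}.
\end{equation}

\subsection{The Hamiltonian}
Put $H_0(P)=|P-P_f|^2+N$ and $\Lambda_P=(H_0(P)+1)^{1/2}$, and define
$$\Q=\Lambda_P^{-1}\F,\qquad \Q^*=\Lambda_P\F,\qquad \Q_1=(N+1)^{-1}\Q .$$
These are weighted $L^2$ spaces of sequences of functions, and as sets they do not depend on $P$. The inequality $1+|k|^2\le2(1+|y-k|^2)(1+|y|^2)$ gives
\begin{equation}\label{peetre}
\|\Lambda_{P-k}^{-1}\psi\|\le\sqrt2\,(1+|k|^2)^{-1/2}\|\Lambda_P\psi\|.
\end{equation}

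By rearrangement, $\int g(k)^2(|y-k|^2+n+1)^{-1}dk\le\alpha(n+1)^{-1/2}$ for all $y\in\R^3$. As in \cite{LS}, the Cauchy--Schwarz inequality then shows that, for $\psi\in\Q$, the integrals defining the components of $a(g)\psi$ converge absolutely almost everywhere, and
$$\|(N+1)^{-1/4}a(g)\psi\|\le\sqrt\alpha\,\|H_0(P)^{1/2}\psi\|.$$
Hence $\|(H_0(P)+\lambda)^{-1/2}a(g)(H_0(P)+\lambda)^{-1/2}\|\le\sqrt\alpha\,\lambda^{-1/4}$ for $\lambda\ge1$. We fix $\lambda\ge1$ with $6\sqrt\alpha\,\lambda^{-1/4}\le1$. Read componentwise, \eqref{H} defines a bounded map $H(P):\Q\to\Q^*$, polynomial in $P$, with
\begin{equation}\label{form}
\tfrac12(H_0(P)+\lambda)\le H(P)+\lambda\le\tfrac32(H_0(P)+\lambda).
\end{equation}
Its restriction to $\{\psi\in\Q:H(P)\psi\in\F\}$ is the usual self-adjoint Fr\"ohlich Hamiltonian. By \eqref{form} and the spectral theorem,
\begin{equation}\label{res}
\|\Lambda_P(H(P)-\zeta)^{-1}\Lambda_P\|\le2+\frac{2|\zeta+\lambda|}{{\rm dist}(\zeta,\sigma(H(P)))}.
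\end{equation}

We note two consequences of the Neumann series for $(H(P)+\lambda)^{-1}$ in powers of $a(g)+a^*(g)$. First, each term preserves positivity. So does $(H(P)-z)^{-1}=\sum_{j\ge0}(z+\lambda)^j(H(P)+\lambda)^{-j-1}$ for $-\lambda\le z<E(P)$. Second, conjugation by $N+1$ at most doubles the bound for $a^*(g)$ and does not increase the bound for $a(g)$, so the series still converges. Since $N+1$ maps $\Q$ to $\Q^*$,
\begin{equation}\label{reg}
(H(P)+\lambda)^{-1}:\Q\to\Q_1\ \text{ is bounded and real analytic in }P.
\end{equation}
In particular, every eigenvector of $H(P)$ lies in $\Q_1$.

\subsection{Commutation Relations}
If $\psi\in\Q_1$, then $a(k)\psi\in\Q$ for almost every $k$. If $\eta\in L^2(\R^3;\Q_1)$ has bounded support, then $a^*[\eta]\in\Q$, and $a^*[\eta]$ depends continuously on $\eta$ for a fixed support. For such $\psi$ and $\eta$, the definitions give the following identities, componentwise and almost everywhere:
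\begin{align}
a(k)H(P)\psi&=(H(P-k)+1)a(k)\psi-g(k)\psi,\label{c1}\\
H(P)a^*[\eta]&=a^*[(H(P-\cdot)+1)\eta(\cdot)]-\textstyle\int g(k)\eta(k)\,dk,\label{c2}\\
a(k)a^*[\eta]&=\eta(k)+a^*[a(k)\eta(\cdot)].\label{c3}
\end{align}
When $H(P)\psi=E\psi$, identity \eqref{c1} becomes the familiar pull-through formula
\begin{equation}\label{pull}
(H(P-k)+1-E)\,a(k)\psi=g(k)\psi\quad\text{for a.e. }k.
\end{equation}

\section{Preliminaries}\label{s3}
We first collect the facts on $E$ that we need, and then develop the two tools described in the Introduction.

\subsection{The Bottom of the Spectrum}
\begin{theorem}[M{\o}ller \cite{Mo} for (i), Polzer \cite{Po} for (ii)]\label{known}\
\begin{itemize}
\item[(i)] For every $P$, $\inf\sigma_{\rm ess}(H(P))=E_*$.
\item[(ii)] $E(P)$ is a nondecreasing function of $p=|P|$. On the interval where $E<E_*$, it is strictly increasing, and it is concave as a function of $p^2$.
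\end{itemize}
\end{theorem}
The convention $\frac12|P-P_f|^2$ for the kinetic energy differs from ours by a dilation. We write $E(p)$ for $E(P)$ when $|P|=p$, and set
$$\delta(q)=E(q)-E(0).$$
The function $E(P)-|P|^2$ is even and is an infimum of affine functions. Hence $E$ is continuous and $\delta(q)\le|q|^2$. Together with Theorem \ref{known}(ii), this gives
\begin{equation}\label{quad}
c\min\{1,|q|^2\}\le\delta(q)\le|q|^2,\qquad q\in\R^3,
\end{equation}
for some $c>0$. The next lemma is the standard Perron--Frobenius argument.

\begin{lemma}\label{PF}
If $E(P)$ is an eigenvalue, then it is simple, and it has a normalized eigenvector $\psi_P\ge0$ with $\psi_P^{(0)}>0$.
\end{lemma}
\begin{proof}
The eigenspace is spanned by real vectors. If $\psi$ is one of them, then the energy of $|\psi|$ is no larger, so $|\psi|$ is also a ground state. If $|\psi|^{(j)}=0$ for all $j\le n$, the $n$th component of the eigenvalue equation gives $\int g(k)|\psi|^{(n+1)}(k,\cdot)dk=0$. Thus $\psi^{(0)}=0$ forces $\psi=0$, and all the assertions follow.
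\end{proof}

In particular, $E(0)$ is a simple isolated eigenvalue. By analytic perturbation theory \cite[Chapter VII]{Ka} and \eqref{reg}, there are $r_0,\gamma\in(0,\frac14)$ with the following properties. For $|q|\le r_0$,
\begin{equation}\label{gap}
\delta(q)\le\gamma,\qquad\sigma(H(q))\setminus\{E(q)\}\subset[E(0)+3\gamma,\infty),\qquad\psi_q^{(0)}\ge\tfrac12\psi_0^{(0)}.
\end{equation}
Moreover, $q\mapsto E(q)$ and $q\mapsto\psi_q\in\Q_1$ extend to bounded holomorphic functions on $\{q\in\C^3:|q|<r_0\}$. By \eqref{quad}, $\delta(q)=|q|^2/(2m)+O(|q|^4)$, where the effective mass $m$ is positive and finite.

\subsection{A Weighted Resolvent Estimate}
In this subsection constants depend only on $\alpha$. Let $|P|\ge2$ and define
$$w(k)=\min\{1,|P-k|\},\qquad V=a^*\big((1-w)g\big)-a\big((w^{-1}-1)g\big).$$
By \eqref{quad}, $w^{-2}$ is comparable to the function \eqref{test}. Since $|q|^{-2}$ is integrable on the unit ball of $\R^3$, the functions $(1-w)g$ and $(w^{-1}-1)g$ have $L^2$ norm at most $C/|P|$. Therefore
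\begin{equation}\label{V}
\|V\psi\|\le C|P|^{-1}\|(N+1)^{1/2}\psi\|.
\end{equation}
The operator $\Gamma(w)$ is an injective contraction that commutes with $H_0(q)$. On $\Q$ we have, componentwise, $\Gamma(w)a^*(g)=a^*(wg)\Gamma(w)$ and $\Gamma(w)a(g)=a(g/w)\Gamma(w)$. Hence, for every $q\in\R^3$,
\begin{equation}\label{conj}
\Gamma(w)H(q)=(H(q)+V)\Gamma(w),\qquad a(k)\Gamma(w)=w(k)\Gamma(w)a(k).
\end{equation}

A general perturbation of size $1/|P|$ would move the eigenvalue $E(q)$. The point of the next proposition is that $V$ does not.

\begin{proposition}\label{key}
There are $P_1\geq2$ and $C>0$ with the following property. If $|P|\ge P_1$, $q\ne0$ and $z\in[E(0)-1,E(0)]$, then $H(q)+V-z:\Q\to\Q^*$ is invertible and
$$\|\Lambda_q(H(q)+V-z)^{-1}\Lambda_q\|\le\frac C{\min\{1,|q|^2\}}.$$
\end{proposition}
\begin{proof}
Let $d=\delta(r_0)\in(0,\gamma]$. By \eqref{res}, \eqref{V} and a Neumann series, we can choose $P_1$ and $C$ so that
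\begin{equation}\label{neu}
\|\Lambda_q(H(q)+tV-\zeta)^{-1}\Lambda_q\|\le C
\end{equation}
whenever $|P|\ge P_1$, $0\le t\le1$, $|\zeta-E(0)|\le1$ and ${\rm dist}(\zeta,\sigma(H(q)))\ge d$. This settles the cases $|q|\ge r_0$ and $z\le E(0)-\gamma$.

In the remaining case, $|q|<r_0$ and $z$ lies in the disc $\Delta=\{|\zeta-E(0)|<2\gamma\}$. By \eqref{gap}, estimate \eqref{neu} holds on $\partial\Delta$. The operators $H(q)+tV$ are closed on the domain of $H(q)$. Their Riesz projections for $\Delta$ depend continuously on $t$, and so have rank one. Thus the spectrum of $H(q)+V$ in $\Delta$ consists of one algebraically simple eigenvalue. By \eqref{conj}, $\Gamma(w)\psi_q\ne0$ is an eigenvector of $H(q)+V$ with eigenvalue $E(q)\in\Delta$. So this eigenvalue is $E(q)$.

Write $\mathcal R(\zeta)=(H(q)+V-\zeta)^{-1}$ and fix $\zeta_0\in\partial\Delta$. The identity
$$\mathcal R(\zeta)=\mathcal R(\zeta_0)+(\zeta-\zeta_0)\mathcal R(\zeta_0)^2+(\zeta-\zeta_0)^2\mathcal R(\zeta_0)\mathcal R(\zeta)\mathcal R(\zeta_0)$$
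extends $\mathcal R(\zeta)$ to an inverse from $\Q^*$ to $\Q$ for $\zeta\neq E(q)$. It also shows that $(E(q)-\zeta)\Lambda_q\mathcal R(\zeta)\Lambda_q$ is holomorphic on $\overline\Delta$. By \eqref{neu} and the maximum principle, this function is bounded by $C$. Since $E(q)-z\ge\delta(q)$, the result follows from \eqref{quad}.
\end{proof}

\subsection{Reduction to a Nonlocal Operator}\label{s33}
We now fix $P_0\ne0$, put $p_0=|P_0|$, and consider $P=pP_0/p_0$ with $p$ near $p_0$. Constants may depend on $P_0$. We abbreviate $H=H(P)$ and $\phi_k=\psi_{P-k}$. By \eqref{pull},
$$a(k)\psi_q=g(k)\,(H(q-k)+1-E(q))^{-1}\psi_q .$$
Since $H(q-k)+1-E(q)\ge1-\gamma$, the right side is real analytic near $(k,q)=(P_0,0)$. We use it as the definition of the left side there, and set
$$K(k,k')=\ip{a(k')\phi_k}{a(k)\phi_{k'}},\qquad L(k,k')=g(k')\ip{\phi_k}{a(k)\phi_{k'}}.$$
All the vectors here are real, so the scalar products can be continued bilinearly. Choose $\rho_0<\frac14\min\{r_0,p_0\}$ so small that $g$, $\phi$, $K$ and $L$ are bounded and holomorphic for complex $p,k,k'$ within distance $2\rho_0$ of $p_0,P_0,P_0$.

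Let $B\subset\R^3$ be the ball with centre $P_0$ and radius $\rho<\rho_0$. We regard $K$ and $L$ as integral operators on $B$, and fix $\rho$ so small that $\|K\|\le\frac12$ on $L^2(B)$. Define
$$J:L^2(B)\to\Q,\quad Jf=a^*[1_Bf\phi],\qquad\qquad G:L^1(B)\to\Q,\quad Gf=\int_Bg(k)f(k)\phi_k\,dk.$$
Thus $Jf$ describes a polaron of momentum $P-k$ and one more phonon of momentum $k$. Maps of this kind are familiar from scattering theory \cite{DG}. Let $T=J^*:\Q^*\to L^2(B)$. For $\chi\in\Q$,
$$(T\chi)(k)=\ip{\phi_k}{a(k)\chi},\qquad (G^*\chi)(k)=g(k)\ip{\phi_k}\chi,\qquad T\Omega=0.$$
Let $\delta_P$ denote multiplication by $\delta(P-k)$. From \eqref{c2}, its adjoint, and \eqref{c3}, we obtain
\begin{equation}\label{int}
(H-E_*)J=J\delta_P-G,\qquad T(H-E_*)=\delta_PT-G^*,\qquad TJ=1+K,\qquad TG=L.
\end{equation}
Since $1+K$ is invertible, every $\psi\in\Q$ has a unique decomposition $\psi=\chi+Jf$ with $T\chi=0$. It satisfies
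\begin{equation}\label{norm}
\|\psi\|^2=\|\chi\|^2+\ip f{(1+K)f},\qquad\psi^{(0)}=\chi^{(0)}.
\end{equation}

Write the spectral parameter as $z=E_*-\kappa^2$. Let $X$ be the Banach space of bounded holomorphic functions on $\{k\in\C^3:|k-P_0|<\rho_0\}$. Such a function is determined by its restriction to $B$. By Montel's theorem, the maps $K,L:L^1(B)\to X$ and $G^*:\F\to X$ are compact. For real $p$ and $\kappa\ge0$, put
$$(Ru)(k)=\frac{u(k)}{\delta(P-k)+\kappa^2}.$$
The local integrability of \eqref{test} means that $R:X\to L^1(B)$ is bounded, uniformly down to $\kappa=0$. We define $\M(p,\kappa):\Q\times X\to\Q^*\times X$ by
\begin{equation}\label{M}
\M(p,\kappa)(\chi,u)=\Big((H+JT-z)\chi+Ju-GRu,\ \ (1+K-LR)u-G^*\chi\Big).
\end{equation}

\begin{proposition}\label{equiv}
Let $p$ be real and near $p_0$, and let $\kappa\ge0$ and $b\in\C$.
\begin{itemize}
\item[(i)] If $\M(p,\kappa)(\chi,u)=(b\Omega,0)$, then $T\chi=0$. If also $Ru\in L^2(B)$, which is automatic for $\kappa>0$, then $\psi=\chi+JRu$ solves $(H-z)\psi=b\Omega$.
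\item[(ii)] For $\kappa>0$, every solution $\psi\in\Q$ of $(H-z)\psi=b\Omega$ arises in this way from exactly one pair $(\chi,u)$.
\end{itemize}
\end{proposition}
\begin{proof}
For (i), apply $T$ to the first equation and subtract the second. By \eqref{int}, this gives $(\delta_P+\kappa^2+1+K)T\chi=0$, so $T\chi=0$. If $Ru\in L^2(B)$, then $(H-z)JRu=Ju-GRu$, and the first equation reads $(H-z)\psi=b\Omega$.

For (ii), decompose $\psi=\chi+Jf$ and put $u=(\delta_P+\kappa^2)f$. The first equation holds by \eqref{int}. Applying $T$ to it gives $u=G^*\chi-Ku+Lf$. Hence $u\in X$ and the second equation holds. Uniqueness follows from that of the decomposition.
\end{proof}

\subsection{Fredholm Property}
The term $JT$ in \eqref{M} vanishes on solutions. Its purpose is to move the essential spectrum away from $E_*$. The compactness argument at the end of the next proof is borrowed from G\'erard \cite{Ge}.

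\begin{lemma}\label{ess}
For $P=P_0$, the number $E_*$ is not in the essential spectrum of the self-adjoint operator $H+JT$.
\end{lemma}
\begin{proof}
Suppose that $\|\varphi_n\|=1$, $\varphi_n\rightharpoonup0$ and $(H+JT-E_*)\varphi_n\to0$ in $\F$. Then $(\varphi_n)$ is bounded in $\Q$. Applying $T$ gives $(\delta_P+1+K)T\varphi_n-G^*\varphi_n\to0$. Since $G^*$ is compact, $T\varphi_n\to0$, and hence $\xi_n:=(H-E_*)\varphi_n\to0$ in $\F$. Replacing $\varphi_n$ by $(E_*+\lambda)(H+\lambda)^{-1}\varphi_n$ changes it by a sequence that tends to zero in $\Q$. So we may assume that $\varphi_n\in\Q_1$, that $\|\varphi_n\|\to1$, and that $\xi_n\to0$ in $\Q$.

Let $A(k)=H(P_0-k)-E(0)+1_B(k)\ip{\phi_k}{\cdot}\phi_k$. By \eqref{quad} and \eqref{gap}, $A(k)\ge c>0$ for all $k\in\R^3$. Combining this with \eqref{form} gives $A(k)\ge c'\Lambda_{P_0-k}^2$. By \eqref{c1},
$$a(k)\varphi_n=g(k)A(k)^{-1}\varphi_n+A(k)^{-1}\big[a(k)\xi_n+1_B(k)(T\varphi_n)(k)\phi_k\big].$$
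The last term tends to zero in $L^2(\R^3;\F)$.

The function $k\mapsto g(k)A(k)^{-1}\in\mathcal L(\Q,\F)$ is norm continuous outside $\partial B\cup\{0\}$. By \eqref{peetre}, its norm is at most $Cg(k)(1+|k|^2)^{-1/2}$, which is square integrable. Given $\epsilon>0$, we can therefore approximate it within $\epsilon$ in $L^2(\R^3;\mathcal L(\Q,\F))$ by a finite sum $\sum_jh_j(k)A_j$. Let $\Pi$ be the orthogonal projection of $L^2(\R^3)$ onto the span of the $h_j$. By \eqref{dG},
$$\limsup_n\ip{\varphi_n}{(1-\Gamma(\Pi))\varphi_n}\le\limsup_n\ip{\varphi_n}{d\Gamma(1-\Pi)\varphi_n}\le C\epsilon^2 .$$
On the other hand, $\Gamma(\Pi)(N+1)^{-1/2}$ is compact, so $\Gamma(\Pi)\varphi_n\to0$. Hence $1\le C\epsilon^2$, which is false for small $\epsilon$.
\end{proof}

\begin{proposition}\label{fred}
The family $\M$ extends holomorphically to a neighbourhood of $(p_0,0)$ in $\C^2$, on which it is Fredholm of index zero.
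\end{proposition}
\begin{proof}
The terms that do not contain $R$ are holomorphic, with $T$ continued as the transpose of $J$. For $GR$ and $LR$, apply Lemma \ref{cont} to the operator-valued functions that send $(p,k)$ to $u\mapsto g(k)u(k)\phi_k$ and to $u\mapsto u(k)L(\cdot,k)$.

Up to a compact operator, $\M(p_0,0)$ is triangular. Its diagonal entries are $H+JT-E_*:\Q\to\Q^*$ and the identity of $X$. By Lemma \ref{ess} and \eqref{form}, the first is Fredholm of index zero. This property is stable under compact perturbations and under small ones.
\end{proof}

\section{Principal Spectral Theory}\label{s4}
We can now decide for which momenta a ground state exists.

\subsection{The Critical Momentum}
\begin{theorem}[Termination of the band]\label{main}
For every $\alpha>0$ there is $P_c\in[1,\infty)$ such that:
\begin{itemize}
\item[(i)] if $|P|<P_c$, then $E(P)<E_*$, and $E(P)$ is a simple isolated eigenvalue of $H(P)$;
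\item[(ii)] if $|P|\ge P_c$, then $E(P)=E(0)+1$, and $H(P)$ has no ground state.
\end{itemize}
\end{theorem}
\begin{proof}
\textbf{Step 1: there is no ground state for large $|P|$.} In this step constants depend only on $\alpha$. Suppose that $|P|\ge P_1$ and that $H(P)$ has a ground state $\psi$. Put
$$\varphi=\frac{\Gamma(w)\psi}{\|\Gamma(w)\psi\|},\qquad z=E(P)-1\in[E(0)-1,E(0)].$$
By \eqref{conj}, $(H(P)+V)\varphi=E(P)\varphi$. Taking the scalar product with $\varphi$ and using \eqref{form} and \eqref{V}, we get $\|\Lambda_P\varphi\|^2\le C+C\|\Lambda_P\varphi\|$. Hence
\begin{equation}\label{kin}
\|\Lambda_P\varphi\|\le C.
\end{equation}
Next apply $w(k)\Gamma(w)$ to \eqref{pull}. By \eqref{conj},
$$(H(P-k)+V-z)\,a(k)\varphi=w(k)g(k)\varphi\quad\text{for a.e. }k.$$
Proposition \ref{key}, \eqref{peetre} and \eqref{kin} now give
\begin{equation}\label{ak}
\|a(k)\varphi\|\le C\,\frac{w(k)g(k)}{w(k)^2}\,\|\Lambda_{P-k}^{-1}\varphi\|\le\frac{C}{w(k)\,|k|\,(1+|k|^2)^{1/2}}.
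\end{equation}
The square root is subadditive, so $|P|^{1/2}\le|P-P_f|^{1/2}+d\Gamma(|k|^{1/2})$. We take the expectation in $\varphi$ and use \eqref{kin}, \eqref{dG} and \eqref{ak}:
$$|P|^{1/2}\le C+C\int_{\R^3}\frac{dk}{|k|^{3/2}(1+|k|^2)}+C\int_{|P-k|<1}\frac{dk}{|P-k|^2}.$$
The right side is finite and independent of $P$. So $|P|$ is bounded in terms of $\alpha$.

By Theorem \ref{known}(i), $E\le E_*$ everywhere, and $E(P)$ is an isolated eigenvalue whenever $E(P)<E_*$. It follows that $P_c:=\sup\{p:E(p)<E_*\}$ is finite. By \eqref{quad}, $P_c\ge1$. Monotonicity, continuity and Lemma \ref{PF} give (i) and the first half of (ii).

\textbf{Step 2: there is no ground state with energy $E_*$.} Let $|P|\ge P_c$ and suppose that $\psi_P$ exists. We argue as is customary in infrared problems. For $|P-k|\le r_0$, take the scalar product of \eqref{pull} with $\psi_{P-k}$. By Lemma \ref{PF}, \eqref{quad} and \eqref{gap},
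$$\|a(k)\psi_P\|\ge\frac{g(k)\ip{\psi_{P-k}}{\psi_P}}{\delta(P-k)}\ge\frac{g(k)\,\psi_0^{(0)}\psi_P^{(0)}}{2|P-k|^2}.$$
The right side is not square integrable near $k=P$. This contradicts $\ip{\psi_P}{N\psi_P}<\infty$.
\end{proof}

\begin{remark}
Step 1 needs a weight such that both $1/w$ and $w/\delta(P-\cdot)$ are locally square integrable. By the Cauchy--Schwarz inequality, such a weight exists exactly when \eqref{test} is locally integrable. This is the test of \cite{DKR,Co}. It fails in dimensions one and two, in agreement with \cite{Sp}.
\end{remark}

\subsection{The Discrete Spectrum}
For $|P|=p$ and $z\notin\sigma(H(P))$, let
$$F(p,z)=\ip\Omega{(H(P)-z)^{-1}\Omega}.$$

\begin{theorem}\label{finite}
For every $P\ne0$, the operator $H(P)$ has finitely many eigenvalues below $E_*$, counted with multiplicity. Moreover, $\kappa\mapsto F(|P|,E_*-\kappa^2)$ extends from small $\kappa>0$ to a meromorphic function near $\kappa=0$.
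\end{theorem}
\begin{proof}
Take $P_0=P$. By Propositions \ref{equiv} and \ref{fred}, for small $\kappa>0$ the operator $\M(p_0,\kappa)$ is invertible exactly when $E_*-\kappa^2$ is not an eigenvalue. Such values of $\kappa$ exist, because the spectrum below $E_*$ is discrete. By the analytic Fredholm theorem, $\M(p_0,\kappa)^{-1}$ is meromorphic near $0$. In particular, eigenvalues do not accumulate at $E_*$ from below. Finally, $F(p_0,E_*-\kappa^2)=\chi^{(0)}$, where $(\chi,u)=\M(p_0,\kappa)^{-1}(\Omega,0)$.
\end{proof}

\begin{remark}
The number of these eigenvalues is not bounded uniformly in $\alpha$; see Mitrouskas and Seiringer \cite{MS}.
\end{remark}

\section{Limiting Properties}\label{s5}
This section describes how the ground state is lost. The behaviour turns out to be that of a three-dimensional Schr\"odinger operator with a zero-energy resonance \cite{JK,KS}, with $|P|$ in the role of the coupling constant. In the first two subsections we use the construction of Section \ref{s33} with $p_0=P_c$.

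\subsection{The Threshold Resonance}
\begin{proposition}\label{reson}
The kernel of $\M(P_c,0)$ is spanned by one vector $(\chi_c,u_c)$, which satisfies $\chi_c^{(0)}=1$ and $u_c(P_0)\ne0$. Moreover, $(\Omega,0)$ is not in the range of $\M(P_c,0)$.
\end{proposition}
\begin{proof}
\textbf{Step 1: uniqueness.} Let $(\chi,u)$ be in the kernel, with $u(P_0)=0$. Then $|Ru|\le C|k-P_0|^{-1}$, so $Ru\in L^2(B)$. By Proposition \ref{equiv}(i) and Theorem \ref{main}(ii), $\chi+JRu=0$. Hence $(\chi,u)=0$ by \eqref{norm}. So the kernel has dimension at most one, and its nonzero elements satisfy $u(P_0)\ne0$.

\textbf{Step 2: existence.} Let $p_n\uparrow P_c$ and $\kappa_n=(E_*-E(p_n))^{1/2}$, so that $\kappa_n\to0$. By Proposition \ref{equiv}(ii), there are ground states $\Psi_n=\chi_n+JRu_n\ge0$, with $J$ and $R$ taken at $(p_n,\kappa_n)$, such that $(\chi_n,u_n)$ is a unit vector in the kernel of $\M(p_n,\kappa_n)$. Then $\M(P_c,0)(\chi_n,u_n)\to0$. Since $\M(P_c,0)$ is Fredholm, a subsequence converges to a unit vector $(\chi,u)$ in its kernel.

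Along a further subsequence, $\Psi_n^{(1)}(k)\to\chi^{(1)}(k)+\phi_k^{(0)}(Ru)(k)$ almost everywhere on $B$. The vacuum component of the eigenvalue equation gives
$$(p_n^2-E(p_n))\,\chi_n^{(0)}=\int_{\R^3}g\,\Psi_n^{(1)}\ge\int_Bg\,\Psi_n^{(1)}.$$
Suppose that $\chi^{(0)}=0$. Then Fatou's lemma shows that $\chi^{(1)}+\phi^{(0)}Ru=0$ on $B$. By \eqref{gap}, $Ru\in L^2(B)$, which is impossible because $u(P_0)\ne0$. Hence $\chi^{(0)}\ne0$, and we rescale to obtain $(\chi_c,u_c)$.

\textbf{Step 3: the range.} Suppose that $\M(P_c,0)(\chi,u)=(b\Omega,0)$. Put $f=Ru$ and $f_c=Ru_c$, which lie in $L^1(B)$. Pair the first equation for $(\chi,u)$ with $\chi_c$, and the first equation for $(\chi_c,u_c)$ with $\chi$. Since $T\chi=T\chi_c=0$, we obtain
$$b=\ip{f_c}{G^*\chi}-\ip{G^*\chi_c}f=\ip{f_c}{Sf}-\ip{Sf_c}f,\qquad S=\delta_P+K\delta_P-L,$$
where the last equality uses the second equations. On $L^2(B)$, the operator $S=T(H-E_*)J$ is symmetric. So the bounded kernel of $K\delta_P-L$ is Hermitian. Also $\int_B\delta_P|f||f_c|<\infty$. Fubini's theorem gives $b=0$.
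\end{proof}

\subsection{Below the Critical Momentum}
For $|P|=p<P_c$, let $Z(p)=(\psi_P^{(0)})^2$. For $\kappa>0$, define the unit vector
$$h_{P,\kappa}(k)=\frac1{\pi(2m)^{3/4}}\,\frac{\kappa^{1/2}}{|P-k|^2/(2m)+\kappa^2}\ \in L^2(\R^3).$$

\begin{theorem}[The end point]\label{end}
Let $\alpha>0$, and put $\kappa(p)=(E_*-E(p))^{1/2}$ for $p<P_c$.
\begin{itemize}
\item[(i)] The functions $\kappa(p)$ and $Z(p)$ extend analytically across $P_c$, and both have a simple zero there. Thus there are $c_1,c_2>0$ such that, as $p\uparrow P_c$,
\begin{align*}
E(p)&=E(0)+1-c_1^2(P_c-p)^2+O((P_c-p)^3),\\
Z(p)&=c_2(P_c-p)+O((P_c-p)^2).
\end{align*}
In particular, $E$ is $C^1$ but not $C^2$ at $P_c$.
\item[(ii)] As $|P|=p\uparrow P_c$, we have $\|\psi_P-a^*(h_{P,\kappa(p)})\psi_0\|\to0$.
\end{itemize}
\end{theorem}
\begin{proof}
Consider the following system for $(\chi,u,D)\in\Q\times X\times\C$:
\begin{equation}\label{border}
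\M(p,\kappa)(\chi,u)-(D\Omega,0)=0,\qquad\chi^{(0)}=1.
\end{equation}
By Proposition \ref{fred}, the left sides define a holomorphic family of Fredholm operators of index zero. By Proposition \ref{reson}, the operator at $(P_c,0)$ is injective. Hence \eqref{border} has a unique solution for $(p,\kappa)$ near $(P_c,0)$. This solution is holomorphic in $(p,\kappa)$, and it equals $(\chi_c,u_c,0)$ at $(P_c,0)$.

For real $p$ and $\kappa>0$, put $f=Ru$ and $\Psi=\chi+Jf$. By Proposition \ref{equiv},
\begin{equation}\label{Psi}
(H-z)\Psi=D\Omega,\qquad\Psi^{(0)}=1.
\end{equation}
Let $\beta=\pi(2m)^{3/4}u_c(P_0)\ne0$, and let $(p,\kappa)\to(P_c,0^+)$. The substitution $k=P+\kappa y$, the bound \eqref{quad} and dominated convergence give $\|\kappa^{1/2}1_Bf-\beta h_{P,\kappa}\|_2\to0$. Both $\|\chi\|$ and $|\ip f{Kf}|\le C\|f\|_1^2$ stay bounded. Moreover, $h_{P,\kappa}^2$ concentrates at $k=P$, where $\phi_k=\psi_0$. By \eqref{norm} and the continuity of $q\mapsto\psi_q\in\Q_1$, it follows that
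\begin{equation}\label{asym}
\kappa\|\Psi\|^2\to|\beta|^2,\qquad\|\kappa^{1/2}\Psi-\beta\,a^*(h_{P,\kappa})\psi_0\|\to0.
\end{equation}

If $z=E_*-\kappa^2<E(p)$, then \eqref{Psi} gives $D(p,\kappa)=1/F(p,z)$. This applies whenever $p\ge P_c$ and $\kappa>0$, so $D$ is real for all real arguments by analyticity. In the same region, the identity $\partial_zF=\|(H-z)^{-1}\Omega\|^2$ gives $\partial_\kappa D=2\kappa\|\Psi\|^2$, and Lemma \ref{mono} gives $\partial_pD\ge2p$. Passing to the limit,
\begin{equation}\label{D}
D(P_c,0)=0,\qquad\partial_\kappa D(P_c,0)=2|\beta|^2>0,\qquad\partial_pD(P_c,0)\ge2P_c>0.
\end{equation}
By the implicit function theorem, the zeros of $D$ near $(P_c,0)$ form the graph of an analytic function of $p$. Its slope at $P_c$ is $-c_1$, where $c_1=(\partial_pD/\partial_\kappa D)(P_c,0)>0$.

For $p<P_c$ close to $P_c$, Proposition \ref{equiv}(ii) applied to $\psi_P/\psi_P^{(0)}$ gives a solution of \eqref{border} at $(p,\kappa(p))$ with $D=0$. So this analytic function extends $\kappa(p)$. Furthermore,
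$$Z(p)=\lim_{z\uparrow E(p)}(E(p)-z)F(p,z)=\lim_{\kappa\downarrow\kappa(p)}\frac{\kappa^2-\kappa(p)^2}{D(p,\kappa)}=\frac{2\kappa(p)}{\partial_\kappa D(p,\kappa(p))}.$$
This proves (i), with $c_2=c_1/|\beta|^2$.

Along the curve $\kappa=\kappa(p)$ we have $\psi_P=\Psi/\|\Psi\|$. By \eqref{asym}, $\psi_P-(\beta/|\beta|)\,a^*(h_{P,\kappa})\psi_0\to0$. Both $\psi_P$ and $a^*(h_{P,\kappa})\psi_0$ are nonnegative, so $\beta>0$. This proves (ii) in the direction of $P_0$. Rotation invariance gives it in all directions.
\end{proof}

\begin{remark}
Part (ii) says that the ground state dissociates into a polaron at rest and one phonon that carries all the momentum. The Fourier transform of $h_{P,\kappa}$ has a Yukawa profile, whose range is of order $(P_c-|P|)^{-1}$.
\end{remark}

\subsection{At and Above the Critical Momentum}
\begin{theorem}\label{density}
Let $|P|\ge P_c$. Put $\nu=-\frac12$ if $|P|=P_c$, and $\nu=\frac12$ if $|P|>P_c$. Near $E_*$, the spectral measure of $H(P)$ in the state $\Omega$ is absolutely continuous, and its density at $E_*+x$ is asymptotic to $c(P)x^\nu$ as $x\downarrow0$, where $c(P)>0$. Consequently, for some $c'(P)>0$,
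$$\ip\Omega{e^{-tH(P)}\Omega}\sim c'(P)\,t^{-1-\nu}e^{-tE_*}\quad\text{as }t\to\infty.$$
\end{theorem}
\begin{proof}
Take $P_0=P$ and $p=|P|$, and put $\Phi(\kappa)=F(p,E_*-\kappa^2)$. This function is holomorphic for ${\rm Re}\,\kappa>0$. By Theorem \ref{finite}, it is meromorphic near $0$, with real Laurent coefficients. If $p=P_c$, then $\Phi(\kappa)=(2|\beta|^2\kappa)^{-1}+O(1)$ by \eqref{D}.

Let $p>P_c$. Lemma \ref{mono} gives $0<\Phi(\kappa)\le(p^2-P_c^2)^{-1}$ for $\kappa>0$, so $\Phi$ is holomorphic at $0$. For small $\kappa>0$, the vector $\xi=(H-z)^{-1}\Omega$ is nonnegative. By Jensen's inequality, $\xi^{(0)}\ge(p^2-z)^{-1}$. Hence \eqref{int} and \eqref{gap} give
$$(T\xi)(k)=\frac{g(k)\ip{\phi_k}\xi}{\delta(P-k)+\kappa^2}\ge\frac c{|P-k|^2+\kappa^2},\qquad k\in B.$$
Therefore $-\Phi'(\kappa)=2\kappa\|\xi\|^2\ge c\kappa\|T\xi\|^2$ is bounded below by a positive constant, and $\Phi'(0)<0$.

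In both cases, Stieltjes inversion shows that the spectral measure has the density $\pi^{-1}{\rm Im}\,\Phi(-i\sqrt x)$ at $E_*+x$ for small $x>0$. There is no atom at $E_*$, by Theorem \ref{main}. The expansions of $\Phi$ give the asymptotics of the density, and its Laplace transform gives the last assertion.
\end{proof}

\section{Discussions}\label{s6}
At every coupling, the ground state band of the three-dimensional Fr\"ohlich polaron ends at a finite momentum. At the end point, the group velocity and the quasi-particle weight both vanish linearly. Two properties of the function \eqref{test} explain this. It is locally integrable, which allows the band to end. It is not locally square integrable, which makes the end point a resonance rather than an eigenvalue.

Our upper bound for $P_c$ depends on the spectral gap of $H(0)$, and we have not estimated it in terms of $\alpha$. Concavity gives $P_c\ge\sqrt{2m}$ \cite{Po}. The results of \cite{MMS,BS} suggest that $P_c/\sqrt{2m}\to1$ as $\alpha\to\infty$, but we do not prove this. Theorem \ref{finite} also leaves out $P=0$, where the singularity of $g$ coincides with that of \eqref{test}.

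\appendix
\section{Appendix}
\subsection{Continuation of Threshold Integrals}
We use the notation of Section \ref{s33}.

\begin{lemma}\label{cont}
Let $h(p,k)$ be holomorphic for $|p-p_0|<\rho_0$ and $|k-P_0|<\rho_0$, with values in a Banach space. Then the integral
$$\int_B\frac{h(p,k)}{\delta(P-k)+\kappa^2}\,dk,$$
defined for real $p$ near $p_0$ and $\kappa\ge0$, extends holomorphically to a neighbourhood of $(p_0,0)$.
\end{lemma}
\begin{proof}
Use polar coordinates $k=P+r\theta$. The boundary of $B$ is given by $r=r_B(p,\theta)$, where $r_B$ is analytic in $p$ near $p_0$, uniformly in $\theta$, and $r_B(p_0,\theta)=\rho$. Fix a small $r_1\in(0,\rho/2)$. The region $r>r_1$ contributes a holomorphic function, because the denominator stays away from zero there.

For the region $r<r_1$, note that $\bar h(p,r)=\int_{S^2}h(p,P+r\theta)d\theta$ is holomorphic and even in $r$. Also $\delta(r\theta)=y(r)^2$, where $y$ is odd and holomorphic near $0$, and $y'(0)=(2m)^{-1/2}$. Let $r(y)$ be the inverse function, put $y_1=y(r_1)$, and define $v$ by
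$$v(p,y^2)=r(y)^2r'(y)\,\bar h(p,r(y)).$$
If $r_1$ is small, then $v$ is holomorphic for $p$ near $p_0$ and $|y|<2y_1$, and $v(p,0)=0$. For small $\kappa>0$, the contribution of this region is
$$\int_0^{y_1}\frac{v(p,y^2)}{y^2+\kappa^2}dy=\int_0^{y_1}\frac{v(p,y^2)-v(p,-\kappa^2)}{y^2+\kappa^2}dy+\frac{v(p,-\kappa^2)}\kappa\Big(\frac\pi2-\arctan\frac\kappa{y_1}\Big).$$
Both terms on the right are holomorphic near $(p_0,0)$. The extension agrees with the integral at $\kappa=0$ by dominated convergence.
\end{proof}

\subsection{Monotonicity in the Momentum}
The following inequality is implicit in Polzer's renewal formula \cite{Po}. The proof uses the Gaussian representation of Mukherjee and Varadhan \cite{MV}.

\begin{lemma}\label{mono}
If $0\le p<p'$ and $z<E(p)$, then $F(p',z)^{-1}-F(p,z)^{-1}\ge p'^2-p^2$.
\end{lemma}
\begin{proof}
Let $s=|P|^2$, and let $W$ be Brownian motion in $\R^3$ with variance $2t$ in each coordinate. Feynman's formula (see \cite{Fe,DS}) states that
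\begin{equation}\label{FK}
U_s(t):=\ip\Omega{e^{-tH(P)}\Omega}=\mathbb E\Big[e^{-iP\cdot W_t}\exp\Big(\alpha\iint_{0<x<y<t}\frac{e^{-(y-x)}}{|W_y-W_x|}\,dx\,dy\Big)\Big].
\end{equation}
Expand the second exponential and insert $r^{-1}=2\pi^{-1/2}\int_0^\infty e^{-v^2r^2}dv$. The case $P=0$ justifies the use of Fubini's theorem. We obtain an integral over finite configurations $\omega=(x_j,y_j,v_j)_j$.

For each $\omega$, weight the Wiener measure by $\exp(-\sum_jv_j^2|W_{y_j}-W_{x_j}|^2)$ and normalize. Under the resulting measure, $W_t$ is a centred isotropic Gaussian vector. Call its variance per coordinate $2\sigma(\omega)$. Then
$$U_s(t)=\int e^{-s\sigma(\omega)}\mu_t(d\omega),$$
where $\mu_t$ is a positive measure that does not depend on $s$.

The increments of $W$ outside $\bigcup_j[x_j,y_j]$ are unaffected by the weight and remain independent of the other increments. So $\sigma(\omega)$ is at least the length of $[0,t]\setminus\bigcup_j[x_j,y_j]$. By independence of increments, the configurations that leave a given time $\tau$ uncovered contribute $U_s(\tau)U_s(t-\tau)$ to $U_s(t)$. Therefore
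$$-\partial_sU_s(t)\ge\int_0^tU_s(\tau)U_s(t-\tau)\,d\tau .$$
Multiply by $e^{zt}$ and integrate over $t>0$. This gives $-\partial_sF(\sqrt s,z)\ge F(\sqrt s,z)^2$ for $s>p^2$, that is, $\partial_s(1/F)\ge1$.
\end{proof}

\end{document}
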